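# The profinite elliptic Grothendieck–Teichmüller group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an automorphism of the profinite reduced pure braid group of three points on a torus which fixes the braids in a disc is a limit of mapping classes. This determines Enriquez's elliptic Grothendieck–Teichmüller group: $\widehat{GT}_{ell}=\widehat B_3\rtimes\widehat{GT}$. It also determines the outer automorphisms of the profinite reduced pure torus braid groups on at least four strands. Every element of the pro-2 elliptic Grothendieck–Teichmüller group is shown to be arithmetic. In arbitrary genus we prove a stable version, and show that the congruence kernel of the mapping class group becomes central after one handle is added.

## 1. Introduction

Let $T$ be a torus and $C_n(T)$ its ordered configuration space. Put $P_{1,n}=\pi_1(C_n(T)/T)$, so that the pure braid group of $T$ is $P_{1,n}\times\mathbb Z^2$.

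Enriquez and Etingof [EE] identify the prounipotent completion of this braid group with $\exp\hat{\mathfrak t}_{1,n}$, using a fibre functor attached to an elliptic curve. Identifications of this kind that respect collisions of points are elliptic associators. They form a torsor under the elliptic Grothendieck–Teichmüller group, which has prounipotent, pro-$\ell$ and profinite versions [E].

This group has two known sources of elements: the genus zero group $GT$, and the mapping class group $B_3$ of the one-holed torus. The basic question is whether there are others. We show that there are none in the profinite and pro-2 cases.

### Previous results

- Enriquez [E] computed the discrete version of $GT_{ell}$. He constructed a splitting $\widehat{GT}_{ell}=\widehat R_{ell}\rtimes\widehat{GT}$ and a map $\widehat B_3\to\widehat R_{ell}$. This map is injective by Asada's theorem [A] that $\widehat{SL_2(\mathbb Z)}\to\operatorname{Out}(\widehat F_2)$ is injective.
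- In genus zero, the outer automorphism groups of configuration space groups were determined by Harbater–Schneps [HS] and Hoshi–Minamide–Mochizuki [HMM].
- In positive genus, Hoshi and Mochizuki [HM2] constructed a surjection onto $\widehat{GT}$ whose kernel contains the mapping classes.
- Minamide–Nakamura [MN] and Boggi [B2] computed automorphism groups of completed mapping class groups. In our problem only the braid group is given, and the mapping class group must be recovered from it.
- Prounipotent analogues are studied in [F], and in the stable range of large genus in [FNW].

To my knowledge, neither $\widehat R_{ell}$ nor the Hoshi–Mochizuki kernel had been determined in any positive genus.

### New results

Fix a closed disc $D\subset T$ containing three base points. Let $G=P_{1,3}$, and let $P\subset G$ be the image of the pure braid group of $D$. The mapping class group $B_3$ of $S=T\setminus\operatorname{int}D$ acts on $G$ and fixes $P$ pointwise.

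**Theorem A.** *Let $\widehat G$ be the profinite or the pro-2 completion of $G$. The group of continuous automorphisms of $\widehat G$ that fix $P$ pointwise is the closure of $B_3$. In the profinite case this closure is $\widehat B_3$.*

**Theorem B.** *Let $\mathcal M=M_{1,\vec 1}$ be the moduli stack over $\mathbb Q$ of elliptic curves with a nonzero tangent vector at the origin.*

1. *$\widehat R_{ell}=\widehat B_3$, so $\widehat{GT}_{ell}=\widehat B_3\rtimes\widehat{GT}$.*
2. *The map $\pi_1(\mathcal M)\to\widehat{GT}_{ell}$ is an isomorphism if and only if $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)\to\widehat{GT}$ is.*
3. *The map from $\pi_1(\mathcal M)$ to the pro-2 group $GT^{(2)}_{ell}$ is surjective.*

Part 3 also uses the recent characteristic 2 proof of the Deligne–Drinfeld conjecture, due to OpenAI, in Willwacher's form [W].

**Theorem C.** *For every $n\ge4$ there is an exact sequence of profinite groups*
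$$1\to\widehat{SL_2(\mathbb Z)}\to\operatorname{Out}(\widehat P_{1,n})\to\widehat{GT}\times \mathfrak S_n\to1 .$$

Now let $S_g$ have genus $g\ge1$ and one boundary component. Let $\pi_g$ be its fundamental group, $\partial$ its boundary loop and $\Gamma_g$ its mapping class group. Write $\check\Gamma_g$ for the closure of $\Gamma_g$ in $\operatorname{Aut}(\widehat\pi_g)$.

Add a puncture near the boundary, with loop $t$. Pushing it gives a homomorphism
$$p:\widehat\pi_g\to\operatorname{Aut}\big((\pi_g*\langle t\rangle)^\wedge\big).$$
This is the action that defines the two-strand pure braid group of $S_g$. Put
$$A_g=\{\alpha\in\operatorname{Aut}(\widehat\pi_g):\ \alpha(\partial)=\partial,\ \ \alpha*\mathrm{id}\text{ normalizes }p(\widehat\pi_g)\}.$$
Then $\check\Gamma_g\subset A_g$. For $h>g$, extend automorphisms of $\widehat\pi_g$ to $\widehat\pi_h$ by the identity on the new handles.

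**Theorem D.** *Let $1\le g<h$.*

1. *$A_g$ normalizes $\check\Gamma_h$.*
2. *$\overline{[A_g,A_g]}\subset\check\Gamma_{2g}$. Consequently $\bigcup_g\check\Gamma_g=\bigcup_g\overline{[A_g,A_g]}$.*
3. *The congruence kernel $\ker(\widehat\Gamma_g\to\check\Gamma_g)$ has central image in $\widehat\Gamma_h$.*

Part 2 describes the stable procongruence mapping class group by a condition on two strands.

**What is not proved.** Enriquez's corresponding question for the prounipotent group, whether $B_3$ is Zariski dense in $R_{ell}$, is not settled here. The equality $A_g=\check\Gamma_g$ in every genus is obtained only conditionally, in §6.3.

**Origin of the ideas.** We move a branch point of a double cover and then forget it. This device is related to the faithfulness proofs in [DDH], [A] and [BER]. The free subgroup of $B_4$ that occurs is the one in [DFG]. The commutator arguments are modelled on Whitehead's lemma.

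## 2. Free products

In §§2–3 a hat denotes either the profinite or the pro-2 completion, the same one throughout. All automorphisms are continuous. The automorphism group of a finitely generated profinite group is profinite.

We use two standard facts about $(A*B)^\wedge$; see [HR] and [RZ, Theorem 9.1.12].

**(F1)** The centralizer of a nontrivial element of $\widehat A$ lies in $\widehat A$.

**(F2)** Every element of finite order is conjugate into $\widehat A$ or $\widehat B$.

By (F1), a completed free product of two nontrivial factors has trivial centre. We also need the following consequence.

**(F3)** The closed subgroup $\overline{\langle\partial\rangle}\subset\widehat\pi_g$ is free of rank one and is the centralizer of $\partial$.

To see this, let $K=\ker(\widehat\pi_g\to H_1(S_g;\mathbb F_2))$. The corresponding cover has $4^g$ boundary components, whose classes in mod 2 homology are distinct. So an element centralizing $\partial$ lies in $K$. Since $\partial$ belongs to a free basis of $K$, (F1) applies.

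## 3. Proof of Theorem A

### 3.1. Subgroups of $G$

Place $z_1,z_2,z_3$ at the vertices of an equilateral triangle centred in $D$. Throughout, $\{i,j,k\}=\{1,2,3\}$. Let $t_{ij}\in P$ be the full twist along the side $z_iz_j$, and let $\zeta\in P$ be the full twist of all three points. The element $\zeta$ is central in $P$.

Forgetting $z_k$ gives a surjection $q_k:G\to G_{ij}\cong P_{1,2}$. Its kernel is
$$N_k=\pi_1(T\setminus\{z_i,z_j\}).$$

Let $F=\pi_1(S)$, a free group of rank two with boundary loop $\partial$. Move $z_k$ radially to $\partial D$, along $\partial D$ to the base point of $S$, around a loop in $S$, and back. This defines $s_k:F\to N_k$, with image $F_k$. Put $V_k=\langle t_{ik},t_{jk}\rangle$. With $\partial$ suitably oriented, the following hold.

**(G1)** By van Kampen's theorem, $N_k$ is the amalgam of $F_k$ and $V_k$ along $s_k(\partial)=\zeta t_{ij}^{-1}$. In particular $N_k=F_k*\langle t_{ik}\rangle$.

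**(G2)** The twist $t_{ij}$ commutes with $F_k$, because the two motions are disjoint.

**(G3)** The map $q_ks_i:F\to G_{ij}$ is an isomorphism taking $\partial$ to $q_k(\zeta)=q_k(t_{ij})$. Hence $G=N_k\rtimes F_i$.

The last decomposition passes to completions: $\widehat G=\widehat N_k\rtimes\widehat F_i$. In the pro-2 case this uses the fact that $F_i$ acts unipotently on $H_1(N_k)$.

**Lemma 3.1.** *In $\widehat G$, the centralizer of $t_{ij}$ is $\overline{\langle t_{ij}\rangle}\times\widehat F_k$. The centralizer of $V_3$ is $\overline{\langle\zeta\rangle}$.*

*Proof.* Write $\widehat G=\widehat N_i\rtimes\widehat F_k$. The second factor centralizes $t_{ij}$. By (G1) and (F1), the centralizer of $t_{ij}$ in the first factor is $\overline{\langle t_{ij}\rangle}$. This proves the first claim.

Since $\zeta=t_{13}s_2(\partial)$, an element centralizing $t_{13}$ has the form $\zeta^mw$ with $w\in\widehat F_2$. If it also centralizes $t_{23}$, then so does $w$. Applying (F1) to $N_2=F_2*\langle t_{23}\rangle$ gives $w=1$. ∎

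Write
$$W_3=\langle a,b,c\mid a^2=b^2=c^2=1\rangle,\qquad d=abc .$$
The surface $S$ is the double cover of a disc branched at three points. Thus $F$ is the subgroup of words of even length in $W_3$, and $d^2=\partial^{\pm1}$.

Let $\iota$ be conjugation by $d$ on $F$. It acts as $-1$ on $H_1(F)$. By Nielsen's theorem $\operatorname{Out}(F)=GL_2(\mathbb Z)$, every automorphism of $F$ that fixes $\partial$ and acts as $-1$ on homology is an odd power of $\iota$.

**Lemma 3.2.** *Let $\Phi\in\operatorname{Aut}(\widehat G)$ fix $P$ pointwise. Then $\Phi$ preserves every $\widehat N_k$ and every $\widehat F_k$. Define $\alpha\in\operatorname{Aut}(\widehat F)$ by $\Phi s_3=s_3\alpha$. Then $\alpha$ fixes $\partial$, commutes with $\iota$, and determines $\Phi$.*

*Proof.* Let $M$ be the closed normal subgroup of $\widehat G$ generated by $V_k$. It is preserved by $\Phi$. The group $\widehat N_k/M$ is the completion of $H_1(T)$, and $G$ acts trivially on it. Since $\widehat G_{ij}$ has trivial centre, $\widehat N_k/M$ is the centre of $\widehat G/M$. So $\Phi$ preserves $\widehat N_k$.

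By (G3) and (F3), $q_k$ is injective on $\overline{\langle t_{ij}\rangle}$. Lemma 3.1 therefore shows that $\widehat F_k$ is the centralizer of $t_{ij}$ in $\widehat N_k$. So $\Phi$ preserves $\widehat F_k$.

Write $\Phi s_k=s_k\alpha_k$. Each $\alpha_k$ fixes $\partial$, since $s_k(\partial)\in P$. As $\Phi$ descends to $\widehat G_{ij}$, we have
$$\alpha_j=\theta_{ij}\alpha_i\theta_{ij}^{-1},\qquad\text{where }\ \theta_{ij}=(q_ks_j)^{-1}(q_ks_i)\in\operatorname{Aut}(F).$$

The automorphism $\theta_{ij}$ fixes $\partial$. It acts as $-1$ on homology, because $z_i-z_j$ identifies $H_1(G_{ij})$ with $H_1(T)$. Hence it is an odd power of $\iota$.

Going around the cycle $3\to1\to2\to3$ shows that $\alpha=\alpha_3$ commutes with an odd power of $\iota$. It also commutes with $\iota^2$, which is conjugation by $\partial^{\pm1}$. So it commutes with $\iota$.

Finally, $\alpha$ determines $\alpha_1$, and $G$ is generated by $P$, $F_1$ and $F_3$. ∎

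### 3.2. A fourth branch point

Put $W_4=W_3*\langle e\mid e^2=1\rangle$. This is the orbifold fundamental group of a disc with four cone points of order two. The braid group $B_4$ acts on it by Artin's formulas: $\sigma_i$ sends the $i$-th pair $(u,v)$ of consecutive generators to $(uvu,u)$.

The interior of the double cover of this disc is a twice-punctured torus. A subdisc containing the first three cone points lifts to $S$, and its complement lifts to a pair of pants. We therefore identify $N_3$ with the even subgroup of $W_4$, in such a way that
$$F_3=F\subset W_3,\qquad V_3=\langle de,ed\rangle .$$

We recall some standard facts about this cover [FM, Chapters 4 and 9].

- The braids $\sigma_1,\sigma_2,\sigma_3$ lift to Dehn twists along a chain of three curves. These twists generate the pure mapping class group of the twice-punctured torus.
- The first two twists generate the mapping class group $B_3$ of $S$. The braid $(\sigma_1\sigma_2)^3$ acts on $W_3$ as conjugation by $d$.
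- The first and third curves cut the torus into two annuli, each containing one puncture. Hence $\eta=\sigma_1\sigma_3^{-1}$ lifts to a push of one puncture around the torus.

Explicitly,
$$\eta:\quad a\mapsto aba,\qquad b\mapsto a,\qquad c\mapsto e,\qquad e\mapsto ece. \tag{1}$$

Let $\rho:\widehat G\to\operatorname{Aut}(\widehat N_3)$ be conjugation. Modulo inner automorphisms, $\rho(G)$ is the group of pushes of $z_1$ in $T\setminus\{z_2\}$. Consider the compact group
$$H=\operatorname{Inn}(\widehat W_4)\cdot\overline{B_4}\subset\operatorname{Aut}(\widehat W_4).$$
The facts above, together with continuity, give
$$\eta|_{\widehat N_3}\in\rho(G),\qquad\rho(\widehat G)\subset H|_{\widehat N_3}. \tag{2}$$

An automorphism of $\widehat W_4$ preserving $\widehat N_3$ is determined by its restriction to $\widehat N_3$. It suffices to check that $\widehat N_3$ has trivial centralizer. That centralizer is normal and meets $\widehat N_3$ trivially. It therefore has order at most two, so it is central, and hence trivial.

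### 3.3. The main argument

Let $\Phi$ and $\alpha$ be as in Lemma 3.2. Since $\alpha$ commutes with $\iota$ and fixes $d^2$, it extends to $\widehat W_3$ by $\alpha(d)=d$.

Call an automorphism of $\widehat W_3$ or $\widehat W_4$ *pure* if it sends every generator to a conjugate of itself. By (F2), $\alpha$ permutes the conjugacy classes of $a,b,c$. After multiplying $\Phi$ by an element of $B_3$, we may assume that $\alpha$ is pure.

Extend $\alpha$ to $\beta\in\operatorname{Aut}(\widehat W_4)$ by $\beta(e)=e$. Then $\beta$ is pure and fixes $V_3$, so it agrees with $\Phi$ on $\widehat N_3$. The restriction of $\Phi$ to $\widehat N_3$ normalizes $\rho(\widehat G)$. By (2), it follows that $\beta\eta\beta^{-1}\in H$. Thus
$$\kappa=\beta\eta\beta^{-1}\eta^{-1}$$
is a pure element of $H$.

Setting $e=1$ defines a continuous homomorphism $\epsilon$ from pure automorphisms of $\widehat W_4$ to pure automorphisms of $\widehat W_3$. On pure braids it forgets the fourth strand. A pure element of $H$ is an inner automorphism times a limit of pure braids. Hence
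$$\epsilon(\kappa)\in\operatorname{Inn}(\widehat W_3)\cdot\overline{B_3}.$$
Applying $\epsilon$ to the identity $\beta=\kappa\cdot\eta\beta\eta^{-1}$ gives
$$\alpha=\epsilon(\kappa)\cdot\epsilon(\eta\beta\eta^{-1}). \tag{3}$$

We compute the second factor. The automorphism $\beta$ preserves $\widehat W_3$ and fixes $abc$ and $e$. By (1), $\eta\beta\eta^{-1}$ preserves $\overline{\langle a,b,e\rangle}$ and fixes $abe$ and $ece$.

Therefore $\epsilon(\eta\beta\eta^{-1})$ preserves the completed dihedral group $\overline{\langle a,b\rangle}$ and fixes $ab$ and $c$. Being pure, it sends $a$ to $(ab)^ma$ for some $m\in\widehat{\mathbb Z}$. These are exactly the formulas for $\sigma_1^m$.

By (3), $\alpha$ is conjugation by some $w\in\widehat W_3$ composed with an element of $\overline{B_3}$. Conjugation by $d$ lies in $B_3$, so we may take $w\in\widehat F$. Both $\alpha$ and $\overline{B_3}$ fix $\partial$, so $w$ centralizes $\partial$. By (F3), $w\in\overline{\langle d^2\rangle}$. Thus $\alpha\in\overline{B_3}$.

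The map $\Phi\mapsto\alpha$ is a continuous injection of compact groups, so $\Phi$ lies in the closure of $B_3$.

It remains to identify this closure in the profinite case. By Asada's theorem, the kernel of $\widehat B_3\to\operatorname{Aut}(\widehat F)$ lies in the closed subgroup generated by the boundary twist. That subgroup acts faithfully, by (F3) and the triviality of the centre of $\widehat F$. ∎

## 4. Proof of Theorem B

We use the following from [E], in both the profinite and the pro-2 setting.

- Elements of $GT_{ell}$ are quadruples $(\lambda,f,g_+,g_-)$. The projection to $(\lambda,f)\in GT$ is a split surjection. Call its kernel $R_{ell}$.
- An element $(1,1,g_+,g_-)$ acts on the completed reduced three-strand torus braid group. It fixes the Artin generators and sends $X_1^\pm$ to $g_\pm(X_1^+,X_1^-)$. Here $X_1^\pm$ are free generators of $F_1$.
- $R_{ell}$ contains the mapping class group $B_3$.
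- There is a homomorphism $\pi_1(\mathcal M)\to\widehat{GT}_{ell}$. It extends the map on the geometric subgroup $\widehat B_3$ and covers $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)\to\widehat{GT}$.

By the second and third items, $R_{ell}$ embeds in the group of Theorem A as a closed subgroup containing $B_3$. So it is the closure of $B_3$. This proves part 1. Part 2 follows from the fourth item.

For part 3 it now suffices to prove the following genus zero statement. I claim no novelty for it; the pro-2 group is also studied in [R].

**Proposition 4.1.** *The map $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)\to GT^{(2)}$ is surjective.*

*Proof.* For a Lie polynomial $\psi(X,Y)$ over $\mathbb F_2$, let $D_\psi$ be the derivation $X\mapsto0$, $Y\mapsto[Y,\psi]$. The Ihara bracket satisfies $[D_\psi,D_\varphi]=D_{\{\psi,\varphi\}}$. Willwacher [W] proves that $\mathfrak{grt}_1(\mathbb F_2)$ is generated by
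$$\psi_3=[X+Y,[X,Y]],\qquad\psi_{n+2}=\{[X,Y],\psi_n\}\quad(n\ge3\text{ odd}).$$

An element $(\lambda,f)$ acts on the free pro-2 group $\mathcal F$ on $x,y$ by $x\mapsto x^\lambda$, $y\mapsto f^{-1}y^\lambda f$. The hexagon relation gives $f\equiv[x,y]^{\pm(\lambda^2-1)/24}$ modulo triple commutators.

Let $GT^n$ consist of the pairs $(1,f)$ with $f$ in the $n$-th term of the lower central series. Then $GT^3=\ker\lambda$. These subgroups are normal, and $[GT^m,GT^n]\subset GT^{m+n}$. Leading terms embed $GT^n/GT^{n+1}$ in the lattice $L_n$ of elements of $\mathfrak{grt}_1(\mathbb Q_2)_n$ with coefficients in $\mathbb Z_2$ [D]. Moreover $L_n/2L_n\subset\mathfrak{grt}_1(\mathbb F_2)_n$.

Let $M_n\subset L_n$ be the submodule of leading terms of Galois elements in $GT^n$. The reductions of the $M_n$ form a Lie subalgebra $\overline M\subset\mathfrak{grt}_1(\mathbb F_2)$. The cyclotomic character is surjective. By Nakayama's lemma and compactness, it is enough to show that every $\psi_n$ lies in $\overline M$.

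Write $\mathbb F_2[[\mathcal F]]=\mathbb F_2\langle\langle X,Y\rangle\rangle$, with $X=x-1$ and $Y=y-1$. Say that an automorphism has *level $n$* if it changes $X$ and $Y$ by terms of degree at least $n+1$. The terms of degree $n+1$ define a derivation, its *symbol*. Commutators add levels and bracket symbols. Squaring doubles the level. An element of $GT^n$ with leading term $\psi$ has level $n$ and symbol $D_{\psi\bmod2}$.

Choose a Galois element $\gamma$ with $\lambda=5$. It has level 2 and symbol $D_{[X,Y]}$. Complex conjugation $(-1,1)$ has level 1 and symbol $\xi:X\mapsto X^2,\ Y\mapsto Y^2$. Their commutator lies in $GT^3$ and has symbol $[\xi,D_{[X,Y]}]=D_{\psi_3}$. So $\psi_3\in\overline M$.

Suppose $\psi_3,\dots,\psi_n\in\overline M$. Then $M_m=L_m$ for $m\le n+1$. Choose a Galois element $u\in GT^n$ with symbol $D_{\psi_n}$. The commutator $[\gamma,u]\in GT^n$ has level $n+2$ and symbol $D_{\psi_{n+2}}$. Its term in $L_n$ therefore lies in $2L_n=2M_n$.

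Multiplying by the square of a Galois element of $GT^n$ moves it into $GT^{n+1}$. A second such correction moves it into $GT^{n+2}$. The squares have level at least $2n>n+2$, so the symbol is unchanged. Hence $\psi_{n+2}\in\overline M$. ∎

## 5. Proof of Theorem C

From now on, hats denote profinite completions.

Label the points $0,\dots,n-1$, where $n\ge4$. Translating point $0$ to the origin identifies $\widehat P_{1,n}$ with the $(n-1)$-st configuration space group of a once-punctured elliptic curve. We use three published results.

**(H1)** Every automorphism of $\widehat P_{1,n}$ permutes the $n$ kernels of the maps forgetting one point [HMM]. Thus $\operatorname{Out}(\widehat P_{1,n})=O\rtimes \mathfrak S_n$, where $O$ preserves each kernel.

**(H2)** The map $O\to\operatorname{Out}(\widehat P_{1,2})$, obtained by retaining the points $0$ and $1$, is injective. This combines the equality $\operatorname{Out}^{F}=\operatorname{Out}^{FC}$ of [HM2, Theorem A] with the injectivity in [Mo, Theorem A].

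**(H3)** Let $V\subset\widehat P_{1,4}$ be the closure of $\langle t_{13},t_{23}\rangle$, called the central tripod. Elements of $O$ preserve its conjugacy class, and its normalizer acts on it by inner automorphisms. The resulting homomorphism $\mathfrak T:O\to\operatorname{Out}(V)$ has image $\widehat{GT}$ [HM2, Theorem C].

The transposition $(2\,3)$ acts trivially on the quotient in (H2), so it commutes with $O$. The centralizer of $O$ in $\mathfrak S_n$ is normal, and is therefore all of $\mathfrak S_n$. Hence
$$\operatorname{Out}(\widehat P_{1,n})=O\times \mathfrak S_n,$$
and (H2) holds for any pair of points.

The group $\widehat{SL_2(\mathbb Z)}$ embeds in $O$ by Asada's theorem. It lies in $\ker\mathfrak T$, because mapping classes can be chosen to fix a disc containing all the points.

Conversely, let $\phi\in\ker\mathfrak T$. Retain only the points $1,2,3$. Then $\phi$ induces an outer automorphism of $\widehat G$ with a representative $\Phi$ that fixes $V_3$ pointwise and preserves every $\widehat N_k$.

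Lemma 3.1 gives $\Phi(\zeta)=\zeta^m$ for some $m\in\widehat{\mathbb Z}$. The automorphism induced on $\widehat G_{13}$ fixes $q_2(t_{13})=q_2(\zeta)$, so $m=1$ by (F3). Since $V_3$ and $\zeta$ generate $P$, Theorem A applies to $\Phi$.

After multiplying $\phi$ by an element of $\widehat{SL_2(\mathbb Z)}$, it is therefore trivial in $\operatorname{Out}(\widehat G)$. By (H2) it is trivial. ∎

## 6. Arbitrary genus

### 6.1. Sliding one foot of a handle

Write $S_h$ as the boundary connected sum of $S_g$ and $S_{h-g}$. Let $\Gamma'$ be the mapping class group of the second summand. Then
$$\pi_h=\pi_g*\langle t,\ell\rangle*\pi'',$$
where $t$ and $\ell$ are the meridian and longitude of handle $g+1$.

Let $Y\subset S_h$ be the boundary connected sum of $S_g$ and an annulus with core $t$. Put $Q=\pi_1(Y)=\pi_g*\langle t\rangle$. Write $\tau_c$ for the Dehn twist about a curve $c$.

Let $U$ be the group of mapping classes of $Y$ that become trivial when the boundary component $t$ is capped with a disc. Birman's exact sequence [FM, §4.2] gives
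$$1\to\langle\tau_t\rangle\to U\to\pi_g\to1.$$
The group $\Gamma_g$ normalizes $U$ and commutes with $\Gamma'$.

**Lemma 6.1.** *The groups $U$ and $\Gamma'$ generate $\Gamma_h$.*

*Proof.* Let $\Lambda$ be the subgroup they generate. It is normalized by $\Gamma_g$.

Let $c$ be the meridian of handle $g$, and let $c'$ be the Lickorish curve joining handles $g$ and $g+1$. The curves $c,c',t$ bound a pair of pants in $Y$. Hence $u=\tau_{c'}\tau_c^{-1}$ lies in $U$.

Put $v=\tau_\ell\in\Gamma'$. The curves $c'$ and $\ell$ meet once, and both are disjoint from $c$. The braid relation for $\tau_{c'}$ and $\tau_\ell$ gives
$$\tau_c=(vuv)(uvu)^{-1}\in\Lambda .$$

The $\Gamma_g$-conjugates of $\tau_c$ generate $\Gamma_g$. So $\Lambda$ contains $\Gamma_g$, $\Gamma'$ and $\tau_{c'}$. These include all the Lickorish generators of $\Gamma_h$ [FM, §4.4]. ∎

**Lemma 6.2.** *The map $\widehat U\to\operatorname{Aut}(\widehat\pi_h)$ is injective. Its image consists of the automorphisms that*

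- *fix $\pi''$;*
- *act on $\widehat Q$ as $p(w)$, for some $w\in\widehat\pi_g$;*
- *send $\ell$ to $v\ell$, where $v\in\widehat Q$ satisfies $p(w)(t)=vtv^{-1}$.*

*Proof.* The loop $\ell$ consists of an arc in $Y$ from the base point to the boundary component $t$, followed by an arc fixed by $U$. An element of $U$ lying over $w$ multiplies the first arc by some $v\in Q$. It therefore conjugates $t$ by $v$. By compactness, every element of $\widehat U$ has the stated form.

For given $w$, (F1) shows that $v$ is determined up to right multiplication by $\overline{\langle t\rangle}$. Profinite powers of $\tau_t$ realize all these choices, faithfully. This proves the description of the image.

Setting $t=1$ sends $v$ to $w^{\pm1}$, with a sign fixed by the convention for pushing. So an element acting trivially has $w=1$. It is then a profinite power of $\tau_t$, and hence trivial. ∎

### 6.2. Proof of Theorem D

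**Part 1.** Let $\alpha\in A_g$, and let $\beta=\alpha*\mathrm{id}\in\operatorname{Aut}(\widehat\pi_h)$. It fixes $t$, $\ell$ and $\pi''$, and its restriction to $\widehat Q$ normalizes $p(\widehat\pi_g)$. By Lemma 6.2, it normalizes the image of $\widehat U$. It also commutes with $\Gamma'$. By Lemma 6.1, it normalizes $\check\Gamma_h$.

**Part 2.** Write $\pi_{2g}=\pi_g^{(1)}*\pi_g^{(2)}$, with boundary loop $\partial_1\partial_2$. The mapping class $\nu$ exchanging the two summands acts by
$$w^{(1)}\mapsto w^{(2)},\qquad w^{(2)}\mapsto\partial_2^{-1}w^{(1)}\partial_2 .$$
Since $\alpha$ fixes $\partial$, we have $\nu(\alpha*\mathrm{id})\nu^{-1}=\mathrm{id}*\alpha$.

By part 1 we may work in the normalizer of $\check\Gamma_{2g}$ modulo $\check\Gamma_{2g}$. There $\alpha*\mathrm{id}$ equals $\mathrm{id}*\alpha$, which commutes with $\alpha'*\mathrm{id}$ for every $\alpha'\in A_g$. Hence $\overline{[A_g,A_g]}\subset\check\Gamma_{2g}$.

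For $g\ge3$ the group $\Gamma_g$ is perfect, so $\check\Gamma_g\subset\overline{[A_g,A_g]}$. The two unions are therefore equal.

**Part 3.** Let $z\in\widehat\Gamma_h$ be the image of an element of the congruence kernel of $\Gamma_g$. It acts trivially on $\widehat\pi_h$, commutes with $\Gamma'$, and normalizes the closure of $U$ in $\widehat\Gamma_h$.

For $u\in U$, the commutator $[z,u]$ lies in that closure and acts trivially on $\widehat\pi_h$. By Lemma 6.2 it is trivial. Lemma 6.1 now shows that $z$ is central. ∎

### 6.3. A conditional sharpening

Let $\Sigma$ be the interior of $S_h$, with $h\ge3$. Let $\check\Gamma(\Sigma)$ be the closure of its mapping class group in $\operatorname{Out}(\widehat\pi_h)$. Consider two statements.

**(S)** The stabilizer in $\check\Gamma(\Sigma)$ of the conjugacy class of a simple closed curve is the closure of its discrete stabilizer.

**(I)** An automorphism of $\check\Gamma(\Sigma)$ that fixes every mapping class supported in some subsurface of genus two is inner.

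Statement (S) is contained in [B1, Theorem 4.5]. Statement (I) is my reading of the injectivity of the restriction maps used for Theorem A of the preprint [B2]. I have not re-derived either, and Theorems A–D use neither.

**Corollary 6.3.** *If (S) and (I) hold, then $A_g=\check\Gamma_g$ for every $g\ge1$.*

*Proof.* Let $\alpha\in A_g$, take $h=g+2$, and put $\beta=\alpha*\mathrm{id}$. By Theorem D, $\beta$ induces an automorphism of $\check\Gamma(\Sigma)$. This automorphism fixes $\Gamma'$, so it is inner by (I).

The centralizer of $\check\Gamma(\Sigma)$ among outer automorphisms preserving the cuspidal inertia subgroups is trivial [HM1, Theorem D]. Hence the outer class of $\beta$ lies in $\check\Gamma(\Sigma)$.

By (S), this class is a limit of mapping classes preserving $S_g$. Restricting to $\widehat\pi_g$ and applying the retraction $\widehat\pi_h\to\widehat\pi_g$ gives $\alpha\in\operatorname{Inn}(\widehat\pi_g)\check\Gamma_g$. Since $\alpha$ fixes $\partial$, (F3) shows that the inner factor is a profinite power of the boundary twist. ∎
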